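\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[left=3.2cm,right=3.2cm,top=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\bn}{\mathbf{n}}
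\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\width}{width}

\begin{document}
\title{Asymptotic realisability is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which homology classes of a smooth projective toric variety are limits of classes of dynamical tropicalisations. For cycles of dimension at least three, we show that no algorithm answers this question, even on one fixed variety. The same holds for limits of irreducible subvarieties, both in homology and in the sense of currents. These results come from a universality theorem: every effectively closed compact convex set is a projection of a slice of the cones concerned.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
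\tableofcontents

\section{Introduction}

This article concerns the inverse problem for the dynamics of the maps
\[
\Phi_m:\T\longrightarrow\T,\qquad (z_1,\dots,z_n)\longmapsto(z_1^m,\dots,z_n^m),
\]
on the torus $\T=(\C^*)^n$. For a subvariety $Z\subseteq\T$ of dimension $p$, Babaee \cite{Bab23} proved that
\[
m^{p-n}\,\Phi_m^*[Z]\longrightarrow\sT_{\trop(Z)},\quad\text{as }m\to\infty,
\]
where $\sT_{\trop(Z)}$ is the tropical current of the fan $\trop(Z)$. This limit is the \emph{dynamical tropicalisation} of $Z$. On any smooth projective toric compactification $X$ of $\T$, its extension by zero has the same class as the closure $\bar Z$. The equidistribution conjecture of Dinh and Sibony, which is discussed alongside this theorem in \cite{Bab23}, has since been proved by Liu, Yang and You \cite{LYY26}. We go in the opposite direction, and ask which classes can be reached, at least in the limit, by dynamical tropicalisations.

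Let us first look at curves. A class of dimension one on $X$ is determined by its degrees on the boundary divisors. If these are non-negative integers, they are the weights of a balanced fan, and this fan is the tropicalisation of a rational curve, possibly counted with a multiplicity. The answer is therefore a finite list of linear inequalities. In general there are three natural cones in $H_{2p}(X,\R)$.

\begin{definition}
Let $X$ be a smooth projective toric variety with open torus $\T$.
\begin{itemize}
\item[(a)] $\Mov_p(X)$ is the closed convex cone generated by the classes of dynamical tropicalisations of dimension $p$, that is, by the classes $[\bar Z]$ with $Z\subseteq\T$. This is the movable cone of Fulger and Lehmann \cite{FL17}.
\item[(b)] $\Trop_p(X)$ is the closed convex cone generated by the classes of the tropical currents of all positively weighted balanced fans of dimension $p$, realisable or not. It contains $\Mov_p(X)$.
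\item[(c)] $\Irr_p(X)$ is the closure of the set of classes $\lambda[Z]$, where $\lambda\geq0$ and $Z\subseteq X$ is irreducible of dimension $p$.
\end{itemize}
\end{definition}

The effective and nef cones of $X$ are rational polyhedral in every dimension, so one may hope for a description of these three cones as well. Our first theorem shows that they can be arbitrarily complicated. We call a convex set \emph{effectively closed} if it is the intersection of a recursively enumerable family of closed rational half-spaces.

\begin{mtheorem}\label{thm:A}
Let $p\geq3$, and let $C\subseteq\R^k$ be an effectively closed compact convex set. There are a smooth projective toric variety $X$, a rational affine subspace $\Lambda\subseteq H_{2p}(X,\R)$, and a rational linear map $\pi:H_{2p}(X,\R)\to\R^k$ such that
\[
\pi\big(\Lambda\cap\Mov_p(X)\big)=\pi\big(\Lambda\cap\Trop_p(X)\big)=\pi\big(\Lambda\cap\Irr_p(X)\big)=C.
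\]
\end{mtheorem}

In particular, these cones need not be semialgebraic. A closer study of their rational points gives our main result.

\begin{mtheorem}\label{thm:B}
For every $p\geq3$ there is a smooth projective toric variety $X$ such that, for each of the cones $\Mov_p(X)$, $\Trop_p(X)$ and $\Irr_p(X)$, no algorithm decides whether a given class in $H_{2p}(X,\Z)$ belongs to the cone. In fact, the set of integral classes in the cone is not recursively enumerable.
\end{mtheorem}

There is also a statement for currents. Let $\sI_p(X)$ be the weak closure of the set of currents $\lambda[Z]$, where $\lambda\geq0$ and $Z$ is irreducible of dimension $p$. The problem of describing this set is central to Demailly's work on extremal currents and the Hodge conjecture \cite{Dem82}. It is undecidable already for the simplest currents on $X$.

\begin{mtheorem}\label{thm:C}
On the variety $X$ of Theorem~\ref{thm:B}, no algorithm decides whether the integration current of a given effective torus-invariant $p$-cycle belongs to $\sI_p(X)$. The set of such cycles is not recursively enumerable.
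\end{mtheorem}

Let us recall what is known about these approximation problems.
\begin{itemize}
\item[(a)] The movable cones of curves and of divisors on a toric variety are rational polyhedral; see the example above and \cite[Chapter 15]{CLS11}.
\item[(b)] Huh \cite{Huh12} determined $\Irr_p$ for a product of two projective spaces in terms of log-concave sequences. For surfaces in $(\P^1)^n$, Huang, Huh, Micha\l ek, Wang and Wang \cite{HHMWW} showed that the Hodge index theorem gives the only condition beyond non-negativity. See the survey \cite{Huh26}.
\item[(c)] Huh \cite{Huh14} raised the question whether the Bergman class of every matroid lies in the cone $\Irr_p$ of the permutohedral variety.
\item[(d)] Babaee and Huh \cite{BH17} used the Hodge index theorem to find a tropical current which is not a limit of effective cycles. See \cite{AB19} for further examples, and \cite{Bab26} for the resulting notion of a Lorentzian current.
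\end{itemize}
Theorem~\ref{thm:B} shows that there is no decidable criterion of the kind in (a) and (b) in general.

The mechanism behind our theorems can be seen in the equation
\[
\mu=\delta_1+\tfrac14\,2_*\mu
\]
for a finite measure on $(0,\infty)$, where $2_*$ is the pushforward by $s\mapsto 2s$. Its only solution has an atom at every power of $2$. Regard $\mu$ as the distribution of the slopes of a Newton polygon. Then $2_*$ comes from squaring one coordinate, and the equality case of the Hodge index theorem expresses an equality of polygons through finitely many intersection numbers. In this way a single homology class can force a polygon with infinitely many edges. With several primes in place of $2$, the edges can record the run of a counter machine.

We remark further that
\begin{itemize}
\item[(a)] Katz and Payne \cite{KP11} proved a universality theorem, in the spirit of Mn\"ev, for the exact realisations of a fixed weighted fan. That problem has bounded degree, whereas ours does not. Undecidability of other problems of unbounded size was proved by Hatami and Norine \cite{HN11} for graph densities, and by K\"uhne and Yashfe \cite{KY22} for multilinear representations of matroids.
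\item[(b)] Our counter machines are those of Minsky \cite{Min67}. Lemma~\ref{lem:energy} rests on the tropical Laplacian of \cite{BH17}.
\item[(c)] We do not settle the case $p=2$. Also, Theorem~\ref{thm:C} concerns irreducible subvarieties. For arbitrary effective cycles, we do not know whether the approximability of an individual tropical current is decidable.
\end{itemize}

Section~\ref{sec:prelim} collects the tropical background, and Section~\ref{sec:measures} encodes convex sets by linear systems of measures. In Section~\ref{sec:toric} we attach a toric variety to such a system. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:A}, and Section~\ref{sec:apps} those of Theorems~\ref{thm:B} and~\ref{thm:C}.

\section{Preliminaries of Tropical Intersection Theory}\label{sec:prelim}

\subsection{Tropical Fans and Their Classes}\label{subs:facts}
A \emph{tropical fan} in $\R^n$ is a balanced rational fan of pure dimension with positive rational weights, considered up to refinement. We allow the zero cycle. We identify a polytope $P$ in the space of characters with its support function
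\[
h_P(\bn)=\max\{-\langle \mathbf m,\bn\rangle:\mathbf m\in P\},
\]
so that linear combinations of rational polytopes are conewise linear functions. For a monomial $\chi$, let $I(\chi)$ be the segment joining $0$ to the exponent of $\chi$. We use the following standard facts; see \cite{FS97,AR10,Kat12,MS15}.

\begin{itemize}
\item[(a)] The products $\cC\cdot f_1\cdots f_j$ of a tropical fan with conewise linear functions are symmetric and multilinear, vanish if some $f_i$ is linear, and satisfy the projection formula. If $P$ is a rational polytope, then $\cC\cdot P$ is a tropical fan. A tropical fan of dimension $p$ is determined by the numbers $\cC\cdot P_1\cdots P_p$.

\item[(b)] Every tropical fan of codimension one equals $\R^n\cdot P$ for some rational polytope $P$. The number $\R^n\cdot P_1\cdots P_n$ is the normalised mixed volume. In particular, if $\bn\in\Z^3$ is primitive and the exponents of $\chi,\chi'$ form a basis of the lattice $\bn^\perp$, then
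\[
\R^3\cdot P\cdot I(\chi)\cdot I(\chi')=\width_P(\bn):=h_P(\bn)+h_P(-\bn).
\]

\item[(c)] Let $X$ be a smooth projective toric variety. The functions which are linear on the cones of its fan give divisor classes, and these generate the cohomology of $X$. A tropical fan $\cC$ of dimension $p$ has a class in $H_{2p}(X,\Q)$, whose degree on a product $f_1\cdots f_p$ of such divisors is $\cC\cdot f_1\cdots f_p$. The class of $\trop(Z)$ is $[\bar Z]$. By \cite[Theorem 4.7]{BH17}, applied on a toric blow-up, the class of $\cC$ is that of the extension by zero of $\sT_\cC$.

\item[(d)] Fix $w\in\R^n$ lying in no rational hyperplane through the origin. For a tropical fan $\cC$ of dimension $p$, put
\[
\ini(\cC)=\sum_{\dim\sigma=n-p}m_\sigma\,[V(\sigma)],
\]
where $V(\sigma)\subseteq X$ is the orbit closure of the cone $\sigma$, and $m_\sigma$ counts the points of $(\cC+w)\cap\sigma$ with their tropical multiplicities. This effective invariant cycle is additive in $\cC$, and has the same class as $\cC$. For $Z\subseteq\T$, the cycle $\ini(\trop(Z))$ is a limit of $\T$-translates of $[\bar Z]$; see \cite[Section 10]{Kat09}, which extends \cite[Theorem 2.2]{DFS07}. One translates along a one-parameter subgroup whose direction is sufficiently close to $w$.
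\end{itemize}

\subsection{An Inequality for Tropical Surfaces}
The Hodge index theorem fails for tropical surfaces \cite{BH17}, and for reducible algebraic surfaces. The following substitute always holds.

\begin{lemma}\label{lem:energy}
Let $\cC$ be a tropical fan of dimension two, and take all products on $\cC$. Let $f,\bar f,g,h$ be conewise linear functions, with $g$ and $h$ convex and $h>0$ away from the origin. Assume that $|f|\leq\bar f$ and $|f|,|g|\leq Kh$. Then $f\cdot f\leq K\,\bar f\cdot h$, and
\[
|f\cdot g|\leq K\,\bar f\cdot h+K\,(h\cdot h)^{1/2}\big(K\,\bar f\cdot h-f\cdot f\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Refine $\cC$ so that its cones are strictly convex and the four functions are linear on each of them. Choose on each ray $\rho$ the vector $e_\rho$ with $h(e_\rho)=1$, and write $f_\rho=f(e_\rho)$. If $\rho$ and $\rho'$ span a two-dimensional cone of $\cC$, let $b_{\rho\rho'}$ be its weight divided by $|\det(e_\rho,e_{\rho'})|$, computed in the lattice of that cone. Otherwise let $b_{\rho\rho'}=0$. The balancing condition reads $\sum_{\rho'}b_{\rho\rho'}e_{\rho'}=a_\rho e_\rho$ for some $a_\rho\in\R$. By definition of the product,
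\[
f\cdot g=\sum_{\rho,\rho'}b_{\rho\rho'}f_\rho g_{\rho'}-\sum_\rho a_\rho f_\rho g_\rho=\sum_\rho\kappa_\rho f_\rho g_\rho-\mathcal E(f,g),
\]
where
\[
\kappa_\rho=\sum_{\rho'}b_{\rho\rho'}-a_\rho,\qquad
\mathcal E(f,g)=\frac12\sum_{\rho,\rho'}b_{\rho\rho'}(f_\rho-f_{\rho'})(g_\rho-g_{\rho'}).
\]
We have $\kappa_\rho\geq0$. This is clear if $a_\rho\leq0$, and otherwise follows by applying the sublinear function $h$ to the balancing condition. The form $\mathcal E$ is positive semidefinite, and $\mathcal E(\cdot,h)=0$. Hence $h\cdot h=\sum\kappa_\rho$ and $\sum\kappa_\rho|f_\rho|\leq\bar f\cdot h$. Since $g\cdot g\geq0$, we obtain
\[
\mathcal E(f,f)\leq K\,\bar f\cdot h-f\cdot f,\qquad \mathcal E(g,g)\leq K^2\,h\cdot h.
\]
The Cauchy--Schwarz inequality for $\mathcal E$ concludes the proof.
\end{proof}

\section{Linear Systems of Measures}\label{sec:measures}

\subsection{Two-sided Systems}
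For a positive integer $g$ and a measure $\mu$ on $(0,\infty)$, let $g_*\mu$ be the pushforward by $s\mapsto gs$. We write $\mu(s)$ for the mass of the point $s$.

\begin{definition}
A \emph{two-sided system} consists of a \emph{side} $\chi_i\in\{x,y\}$ for each $i=0,\dots,r$, and finitely many equations
\begin{equation}\label{eq:system}\tag{I}
\sum_{\chi_i=x}c_{\ell i}\,\mu_i+\frac1{g_\ell}\sum_{\chi_i=y}c_{\ell i}\,(g_\ell)_*\mu_i=0,
\end{equation}
indexed by $\ell$, with $c_{\ell i}\in\Q$ and $g_\ell\in\Z_{>0}$. A \emph{solution} is a tuple $\mu=(\mu_1,\dots,\mu_r)$ of finite non-negative Borel measures on $(0,\infty)$ which satisfies these equations with $\mu_0=\delta_1$.
\end{definition}

Any finite system of rational linear \emph{inequalities} between measures of the form $g_*\mu_i$ can be made two-sided. Put $\mu_0$ and the original unknowns on the side $y$. For each term $g_*\mu_i$ which occurs, including those with $g=1$, add an unknown $\mu_{i,g}$ on the side $x$ and the equation $\mu_{i,g}=g_*\mu_i$. For each inequality $\sum c_{i,g}\,g_*\mu_i\geq0$, add an unknown $\lambda$ on the side $x$ and the equation $\lambda=\sum c_{i,g}\,\mu_{i,g}$. The solutions of the two systems correspond bijectively.

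Let $\sB$ be the Banach space of $r$-tuples of signed measures on $\Z_{>0}$ for which the norms
\[
\|\mu_i\|=\sum_s s\,|\mu_i(s)|
\]
are finite. Let $\sB_N$ be the set of non-negative tuples with $\|\mu_i\|\leq N$ for all $i$. A tuple is \emph{rational} if it is finitely supported and has rational masses. A \emph{continuous polynomial} on an affine subspace of $\sB$ is a continuous function whose restriction to each finite-dimensional affine subspace is a polynomial.

\subsection{Counter Machines}
Let $E$ be a recursively enumerable set of non-zero pairs $(a,b)\in\Z_{\geq0}^{k+1}\times\Z_{\geq0}^{k+1}$. For $\zeta\in\R^k$, set $\zeta_0=1$ and $a\cdot\zeta=\sum_{i=0}^ka_i\zeta_i$. Define
\[
C_E=\{\zeta\in[0,1]^k:\ a\cdot\zeta\geq b\cdot\zeta\ \text{ for all }(a,b)\in E\}.
\]

\begin{proposition}\label{prop:machine}
There are a two-sided system with $\chi_1=\dots=\chi_k=y$, and a positive integer $N$, with the following properties.
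\begin{itemize}
\item[(a)] For every solution there is $\zeta\in C_E$ with $\mu_i=\zeta_i\delta_1$ for $1\leq i\leq k$.
\item[(b)] Every $\zeta\in C_E$ arises from a solution in $\sB_N$.
\item[(c)] Let $\zeta\in(0,1]^k$ be rational, and assume that for some $\epsilon>0$,
\begin{equation}\label{eq:margin}\tag{II}
(1-\epsilon)\,a\cdot\zeta\geq(1+\epsilon)\,b\cdot\zeta\quad\text{for all }(a,b)\in E.
\end{equation}
Then there is a closed affine subspace $\sA\subseteq\sB$, on which $\mu_i=\zeta_i\delta_1$ for $1\leq i\leq k$, such that the rational tuples are dense in $\sA$, and every continuous polynomial on $\sA$ which vanishes at the solutions in $\sA\cap\sB_N$ is zero.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in the following steps.
\medskip

Step 1. \emph{The machine.} A counter machine has finitely many states, and finitely many counters with values in $\Z_{\geq0}$. In each state other than the halting state it carries out one of two kinds of instruction. Either it increments a counter and moves to a specified state, or it tests a counter, decrements it if it is positive, and moves to one of two states according to the test. By \cite[Chapters 11 and 14]{Min67}, there is a machine which, started with $(a,b)$ in its input counters and zero in the others, halts if and only if $(a,b)\in E$. We may assume that the initial state is not the halting state and is never re-entered.

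Label the counters by a set $J$ of primes, and let $J_0=\{\alpha_0,\dots,\alpha_k,\beta_0,\dots,\beta_k\}$ label the input counters. For $J'\subseteq J$, let $S(J')$ be the multiplicative monoid generated by $J'$, and let $T_{J'}=\sum_{q\in J'}q_*$. The contents of the counters are the exponents of an integer $s\in S(J)$. We write $|s|$ for the number of prime factors of $s$, with multiplicity, and $o(s)$ for the number of its ordered factorisations into primes.

The instructions give finitely many \emph{transitions} $e$, each with a source state, a target state and a triple $(g_e,g'_e,J_e)$. The transition replaces $g_es$ by $g'_es$, for $s\in S(J_e)$. The triple is $(1,q,J)$ for an increment of $q$, it is $(q,1,J)$ for a decrement, and it is $(1,1,J\setminus\{q\})$ for a test which finds zero. Exactly one transition applies to each non-halting configuration.
\medskip

Step 2. \emph{The system.} Put
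\[
\omega=\Big(2\sum_{q\in J}q\Big)^{-1},\qquad\kappa=\frac\omega4,\qquad\theta=\frac{\omega}{10|J|}.
\]
The unknowns are $\mu_1,\dots,\mu_k$, together with $u_i,v_i$ for $0\leq i\leq k$, and $w_e,\nu_e$ for each transition. We impose
\begin{gather}
\mu_i\leq\delta_1,\label{eq:m1}\\
u_i\leq\mu_i+\theta\,T_{J_0}u_i,\qquad v_i\geq\mu_i+\theta\,T_{J_0}v_i,\label{eq:m2}\\
w_e\leq\delta_1+\omega\,T_{J_e}w_e,\qquad\nu_e\leq w_e,\label{eq:m3}
\end{gather}
and, for each state $\sigma$,
\begin{equation}\label{eq:m4}
\sum_{e\text{ from }\sigma}(g_e)_*\nu_e\ \geq\
\begin{cases}
\theta\sum_{i=0}^k\big((\beta_i)_*v_i-(\alpha_i)_*u_i\big)&\text{if $\sigma$ is initial},\\[3pt]
\kappa\sum_{e\text{ to }\sigma}(g'_e)_*\nu_e&\text{otherwise}.
\end{cases}
\end{equation}
We make this system two-sided as above. Consider the measure
\[
G=\sum_{j\geq0}(\theta\,T_{J_0})^j\delta_1=\sum_{s\in S(J_0)}\theta^{|s|}o(s)\,\delta_s.
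\]
If $s\neq1$ encodes the input $(a,b)$, the formula for multinomial coefficients gives
\begin{equation}\label{eq:m5}
\theta\,\big((\alpha_i)_*G\big)(s)=\frac{a_i}{|s|}G(s),\qquad\theta\,\big((\beta_i)_*G\big)(s)=\frac{b_i}{|s|}G(s).
\end{equation}

Step 3. \emph{Proof of} (a). By \eqref{eq:m1}, $\mu_i=\zeta_i\delta_1$ with $\zeta\in[0,1]^k$. The operators $\theta T_{J_0}$ and $\omega T_{J_e}$ multiply the total mass by at most $1/2$. Iterating \eqref{eq:m2} and \eqref{eq:m3}, we find that $u_i\leq\zeta_iG\leq v_i$, and that $w_e$ and $\nu_e$ are carried by $S(J_e)$.

Suppose that $b\cdot\zeta>a\cdot\zeta$ for some $(a,b)\in E$, encoded by $s$. By \eqref{eq:m5}, the right-hand side of \eqref{eq:m4} for the initial state has positive mass at $s$. Then so does the left-hand side. Thus $\nu_e(s/g_e)>0$ for the unique transition $e$ which applies, and the right-hand side of \eqref{eq:m4} is positive at the next configuration. By induction, it is positive at every configuration of the run. The run reaches the halting state, where the left-hand side is an empty sum. This is a contradiction.
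\medskip

Step 4. \emph{Proof of} (b). Let $\zeta\in[0,1]^k$ satisfy \eqref{eq:margin} with $0\leq\epsilon\leq1/2$. Any point of $C_E$ does so with $\epsilon=0$. Put $\epsilon_j=(1-2^{-j-1})\epsilon$ and $\mu_i=\zeta_i\delta_1$, and define
\[
u_i(s)=(1-\epsilon_{|s|})\zeta_iG(s),\quad v_i(s)=(1+\epsilon_{|s|})\zeta_iG(s),\quad w_e(s)=(1-\epsilon_{|s|})\,\omega^{|s|}o(s),
\]
the last for $s\in S(J_e)$. To define $\nu_e$, run the machine from every input $s\neq1$ which does not encode an element of $E$. These runs are infinite. If step $j\geq0$ of the run from $s$ uses $e$ to replace $g_es'$ by $g'_es'$, we add $2G(s)(2\kappa)^j$ to $\nu_e(s')$. In that case $|s'|\leq|s|+j$, and hence
\[
\omega^{-|s'|}\nu_e(s')\leq2\sum_{s\neq1}\omega^{-|s|}G(s)\sum_{j\geq0}\Big(\frac{2\kappa}{\omega}\Big)^j\leq\frac49<\frac12\leq\omega^{-|s'|}w_e(s').
\]
So $\nu_e\leq w_e$. The other inequalities in \eqref{eq:m2} and \eqref{eq:m3} hold because $\epsilon_j$ is non-negative and non-decreasing.

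For a non-initial state, the left-hand side of \eqref{eq:m4} is twice the right-hand side. For the initial state, the mass of the right-hand side at an input $s\neq1$ is
\[
\frac{G(s)}{|s|}\Big((1+\epsilon_{|s|-1})\,b\cdot\zeta-(1-\epsilon_{|s|-1})\,a\cdot\zeta\Big).
\]
If $(a,b)\in E$, this is at most zero. If not, it is at most $\frac32G(s)$, while the left-hand side has mass $2G(s)$. We have therefore found a solution.

All the measures above have norm at most $3$. The additional unknowns of the two-sided system are fixed linear combinations of dilates of these measures and of $\delta_1$. Their norms are then bounded by an integer $N\geq3$ which depends only on the system.
\medskip

Step 5. \emph{Proof of} (c). Take the solution $\mu^*$ of Step 4 with $\epsilon>0$. Now $0<\epsilon_j<\epsilon_{j+1}<\epsilon$ and all $\zeta_i>0$. Step 4 then shows that each inequality in \eqref{eq:m2}--\eqref{eq:m4} is strict at every point at which one of its terms has an atom.

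Let $\sA\subseteq\sB$ consist of the tuples obtained from $\mu^*$ by changing arbitrarily the masses of the existing atoms of $u_i,v_i,w_e,\nu_e$, and recomputing the additional unknowns by their linear formulas. The rational tuples are dense in $\sA$. So is the union of the finite-dimensional affine subspaces in which only a given finite set of these atoms is changed. In each such subspace, any sufficiently small decrease of the masses affects only finitely many strict inequalities, and gives a solution in $\sB_N$. A continuous polynomial which vanishes at these solutions therefore vanishes on each such subspace, and hence on $\sA$.
\end{proof}

\section{The Toric Setting}\label{sec:toric}

We fix the system \eqref{eq:system} and the integer $N$ of Proposition~\ref{prop:machine}.

\subsection{The Toric Variety}
Let $\T$ be the torus with coordinates $t,x,y$ and $z_{i1},z_{i2},z_{i3}$, for $1\leq i\leq r$. The three-dimensional torus with coordinates $t,x,y$ is the \emph{base}, and we write $(\tau,\xi,\eta)\in\R^3$ for its tropical coordinates. Identifying monomials with their exponents, we define the squares
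\[
R_i=\operatorname{conv}\{1,\ t^N,\ \chi_i^N,\ t^N\chi_i^N\},\qquad0\leq i\leq r,
\]
and the polytopes
\[
A_i=\operatorname{conv}\{z_{i1},z_{i2},z_{i3}\},\qquad B_i=\operatorname{conv}(A_i\cup R_i),\qquad1\leq i\leq r.
\]
For $i=0$, we let $A_0$ be the convex hull of the non-zero lattice points of $R_0$, and $B_0=R_0$. Finally, put $F_\ell=I(x/y^{g_\ell})$.

Choose a smooth projective toric compactification $X_0$ of the base, on which
\[
I(t),\ I(x),\ I(y),\ I(y/t),\ I(y/t^2),\ A_0\ \text{ and all }F_\ell
\]
define nef divisors. The squares $R_i$ then do so too. On $X'=X_0\times(\P^2)^r$, the triangle $A_i$ is the hyperplane class of the $i$-th plane. We let $X$ be the fibre product over $X'$ of the $\P^1$-bundles of rank one quotients
\[
\P\big(\cO(A_i)\oplus\cO(R_i)\big),\qquad1\leq i\leq r.
\]
This is a smooth projective toric variety with torus $\T$, and $B_i$ is the $i$-th tautological class. Its cohomology is generated by the $A_i$, the $B_i$ and the divisors of $X_0$. The quotients $\cO(R_i)$ embed $X'$ in $X$ as an invariant subvariety, on which $B_i=R_i$.

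Consider on $X$ the divisors
\[
D_i=R_i-A_i,\qquad\Delta_\ell=\sum_{i=0}^rc_{\ell i}D_i,\qquad H=I(t)+I(x)+I(y)+\sum_{i=0}^rB_i.
\]
Note that the polytope $H$ has full dimension.

\begin{definition}
Let $\Lambda\subseteq H_6(X,\R)$ be the set of classes on which, for all $i$ and $\ell$,
\begin{gather}
I(t)\cdot I(x)\cdot I(y)=1,\label{eq:L1}\\
A_i\cdot I(t)\cdot I(\chi_i)=0,\label{eq:L2}\\
(B_i-A_i)\cdot H\cdot F_\ell=(B_i-R_i)\cdot H\cdot F_\ell=0,\label{eq:L3}\\
\Delta_\ell\cdot\Delta_\ell\cdot F_\ell=0.\label{eq:L4}
\end{gather}
Let $\pi:H_6(X,\R)\to\R^k$ be the map whose $i$-th coordinate is the degree of
\[
D_i\cdot I(x)\cdot\big(2I(y/t)-I(y)-I(y/t^2)\big).
\]
\end{definition}

\subsection{Polygons and Invariant Cycles}\label{subs:Gamma}
For a signed measure $\nu$ on $\Z_{>0}$ of finite norm, define
\[
\varphi_\nu(\tau,\xi)=\sum_s\nu(s)\min(s\tau,\xi)\quad\text{for }\tau,\xi\geq0,
\]
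and extend $\varphi_\nu$ by zero to $\R^2$. We have
\begin{equation}\label{eq:phi}\tag{III}
-\frac{d^2}{d\xi^2}\varphi_\nu(1,\xi)=\nu\ \text{ on }(0,\infty),\qquad\varphi_\nu(\tau,\xi/g)=\frac1g\,\varphi_{g_*\nu}(\tau,\xi).
\end{equation}
For $\mu\in\sB$, we regard $\varphi_{\mu_i}$ as a function on $\R^3$, of the variables $(\tau,\xi)$ if $\chi_i=x$, and of $(\tau,\eta)$ if $\chi_i=y$. Set
\[
Q_i(\mu)=R_i-\varphi_{\mu_i}.
\]
In particular $Q_0(\mu)=A_0$. Let $Q_{i,s}$ be the polygon obtained from $R_i=[0,N]^2$ by cutting off the origin along the segment from $(N,0)$ to $(0,N/s)$. Then
\begin{equation}\label{eq:mink}\tag{IV}
Q_i(\mu)=R_i+\sum_s\frac{s\,\mu_i(s)}{N}\,(Q_{i,s}-R_i).
\end{equation}
For $\mu\in\sB_N$ this is a convex combination. Thus $Q_i(\mu)$ is then a convex body in $R_i$ which contains the three non-zero vertices of $R_i$.

For $\bk\in\{0,1,2\}^r$ with $\sum k_i\leq3$, write $Q(\mu)^{\bk}=\prod_iQ_i(\mu)^{k_i}$. Let $\P^{\bk}\subseteq(\P^2)^r$ be the product of the subspaces spanned by the first $k_i+1$ coordinate points. Using the operation $\ini$ of Subsection~\ref{subs:facts} on $X_0$, we define a real invariant $3$-cycle on $X'\subseteq X$ by
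\[
\Gamma(\mu)=\sum_{\bk}\ini\big(\R^3\cdot Q(\mu)^{\bk}\big)\times\P^{\bk}.
\]
Here we expand the products multilinearly by \eqref{eq:mink}. The cycles $\ini(\R^3\cdot P_1\cdots P_j)$, with the polygons $P_1,\dots,P_j$ among the $R_i$ and $Q_{i,s}$, are effective. Their degrees are uniformly bounded, by the monotonicity of mixed volumes. The series therefore converges absolutely, and $\Gamma$ is a continuous polynomial map from $\sB$ to the finite-dimensional space of real invariant $3$-cycles. It sends rational tuples to rational cycles.

\section{A Proof for Theorem~\ref{thm:A}}\label{sec:proof}

\subsection{From Classes to Solutions}

\begin{proposition}\label{prop:sound}
If $\gamma\in\Lambda$ belongs to $\Trop_3(X)$ or to $\Irr_3(X)$, then $\pi(\gamma)\in C_E$.
\end{proposition}

\begin{proof}
We extract a solution of \eqref{eq:system} from a sequence approximating $\gamma$.
\medskip

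Step 1. \emph{The approximating sequence.} In the first case, $\gamma$ is the limit of the classes of tropical fans $\cC_j$, and we write $\langle f_1f_2f_3\rangle_j=\cC_j\cdot f_1\cdot f_2\cdot f_3$. In the second case, $\gamma=\lim\lambda_j[Z_j]$ with $Z_j$ irreducible, and by \eqref{eq:L1} we may assume that $Z_j$ dominates $X_0$. Any rational polytope of the base then defines a nef divisor on a suitable resolution of $Z_j$. We write $\langle f_1f_2f_3\rangle_j$ for $\lambda_j$ times the intersection number there. In both cases the $f_i$ may be divisors of $X$ or rational polytopes of the base. If they are all divisors of $X$, these numbers converge to the degree on $\gamma$.

In the second case too, the numbers which involve only the $A_i$ and polytopes of the base are computed by a tropical fan. Indeed, project $Z_j$ to $X'$ and move it by a general element of $\mathrm{PGL}_3(\C)^r$. These numbers do not change, and the result meets the open torus of $X'$.
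\medskip

Step 2. \emph{The measures.} The pushforward of this fan to the base is $d_j\R^3$, where $d_j\to1$ by \eqref{eq:L1}. The pushforward of its product with $A_i$ is a tropical fan of codimension one, so it equals $\R^3\cdot P_{ij}$ for a polytope $P_{ij}$. For $i=0$ we can take $P_{0j}=d_jA_0$. For a primitive $\bn\in\Z^3$, and monomials $\chi,\chi'$ which give a basis of $\bn^\perp$, we obtain
\[
\langle D_i\,I(\chi)\,I(\chi')\rangle_j=d_j\width_{R_i}(\bn)-\width_{P_{ij}}(\bn).
\]
Taking $\chi,\chi'$ among $t,x,y$ shows that the diameters of the $P_{ij}$ are bounded. After translating and passing to a subsequence, $P_{ij}$ converges to a compact convex set $P_i$ for each $i$. Therefore
\begin{equation}\label{eq:psi}
\langle D_i\,I(\chi)\,I(\chi')\rangle_j\longrightarrow\psi_i(\bn):=\width_{R_i}(\bn)-\width_{P_i}(\bn).
\end{equation}
By \eqref{eq:L2}, $P_i$ lies in a plane parallel to $R_i$. Hence $\psi_i$ depends only on $(\tau,\xi)$ if $\chi_i=x$, and only on $(\tau,\eta)$ if $\chi_i=y$. We regard it as a function of these two variables. As $\width_{R_i}$ is linear on the positive quadrant, $s\mapsto\psi_i(1,s)$ is concave and Lipschitz on $[0,\infty)$. Thus
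\[
\mu_i:=-\frac{d^2}{ds^2}\psi_i(1,s)
\]
is a finite non-negative measure on $(0,\infty)$. By \eqref{eq:phi}, $\mu_0=\delta_1$.
\medskip

Step 3. \emph{The equality case.} We claim that, for every $\ell$ and every monomial $\chi$ of the base,
\begin{equation}\label{eq:claim}
\langle\Delta_\ell\,I(\chi)\,F_\ell\rangle_j\longrightarrow0.
\end{equation}
This does not follow formally from the equations of $\Lambda$, because $I(\chi)$ need not be a divisor of $X$.

In the first case, we apply Lemma~\ref{lem:energy} to the tropical surface $\cC_j\cdot F_\ell$. Take $f=\Delta_\ell$ and $g=I(\chi)$, let $h$ be a rational translate of $H$ with the origin in its interior, and put
\[
\bar f=\sum_i|c_{\ell i}|\,\big((B_i-A_i)+(B_i-R_i)\big).
\]
We have $|f|\leq\bar f$, since $B_i$ contains both $A_i$ and $R_i$. The constant $K$ can be chosen independently of $j$. The numbers $h\cdot h$ are bounded, while $\bar f\cdot h\to0$ by \eqref{eq:L3} and $f\cdot f\to0$ by \eqref{eq:L4}. The claim follows.

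In the second case, the Hodge index theorem shows that the form $(f,g)_j=\langle fgF_\ell\rangle_j$ has at most one positive eigenvalue, since $F_\ell$ is nef. The numbers $(H,H)_j$ converge, and $(H,H)_j\geq2(I(t),I(y))_j=2d_j$. So the form is negative semidefinite on the orthogonal complement of $H$. By \eqref{eq:L3} and \eqref{eq:L4}, both $(\Delta_\ell,H)_j$ and $(\Delta_\ell,\Delta_\ell)_j$ tend to zero. Moreover, $(I(\chi),I(\chi))_j=0$. The numbers $(I(\chi),H)_j\geq0$ are bounded, because a translate of $I(\chi)$ lies in a multiple of the cube $I(t)+I(x)+I(y)$. We now project $\Delta_\ell$ and $I(\chi)$ to the orthogonal complement of $H$, and the Cauchy--Schwarz inequality gives \eqref{eq:claim}.
\medskip

Step 4. \emph{The equations.} Let $\bn$ be a primitive vector in the plane $\xi=g_\ell\eta$. The exponent of $x/y^{g_\ell}$ is a primitive vector of $\bn^\perp$, and can be completed to a basis. By \eqref{eq:psi} and \eqref{eq:claim}, $\sum_ic_{\ell i}\psi_i(\bn)=0$. By homogeneity and continuity this holds on the whole plane, so that
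\[
\sum_{\chi_i=x}c_{\ell i}\,\psi_i(1,s)+\sum_{\chi_i=y}c_{\ell i}\,\psi_i(1,s/g_\ell)=0.
\]
Differentiating twice gives \eqref{eq:system}. By Proposition~\ref{prop:machine}.a, there is $\zeta\in C_E$ with $\mu_i=\zeta_i\delta_1$ for $1\leq i\leq k$. Finally, by \eqref{eq:psi}, the $i$-th coordinate of $\pi(\gamma)$ is
\[
2\psi_i(1,1)-\psi_i(1,0)-\psi_i(1,2)=\zeta_i.\qedhere
\]
\end{proof}

\subsection{From Solutions to Subvarieties}
Let $\sI^\circ\subseteq\sI_3(X)$ be the weak closure of the set of currents $\lambda[Z]$, where $\lambda\geq0$ and $Z$ is an irreducible threefold which meets $\T$. This set is invariant under $\T$. The classes of its elements lie in all three of our cones.

\begin{proposition}\label{prop:construct}
\begin{itemize}
\item[(a)] For $\mu\in\sB_N$, the degree on $\Gamma(\mu)$ of a cubic monomial in the $A_i$, the $B_i$ and nef divisors of $X_0$ is the mixed volume obtained by replacing $A_i$ with $Q_i(\mu)$ and $B_i$ with $R_i$.
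\item[(b)] The convex hull of $\Gamma(\sB_N)$ is contained in $\sI^\circ$.
\end{itemize}
\end{proposition}

\begin{proof}
By continuity, it suffices to consider rational tuples $\mu^1,\dots,\mu^l\in\sB_N$ and positive rational weights $\lambda_1,\dots,\lambda_l$ with sum one. For $l=1$ we will pull the base back by $\Phi_m$, and take the graph of general polynomials with Newton polygons $mQ_i(\mu^1)$. To keep the graph irreducible for $l>1$, we place the tuples at different points of a cover of the $t$-line.
\medskip

Step 1. \emph{The threefold.} Choose $m$ such that each $m_j=m\lambda_j$ is an integer, and the image $Q_i^j$ of $Q_i(\mu^j)$ under $(a,b)\mapsto(m_ja,mb)$ is a lattice polygon. On $(\P^1)^3$, with coordinates $T,U_x,U_y$, put
\[
t=\prod_{j=1}^l(T-j)^{m_j},\qquad x=U_x^m,\qquad y=U_y^m.
\]
This map has degree $m^3$. For $1\leq i\leq r$, write $U=U_{\chi_i}$, and let $V_i$ be the span of the polynomials
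\[
(T-j)^a\,U^b\prod_{j'\neq j}(T-j')^{Nm_{j'}},\qquad1\leq j\leq l,\quad(a,b)\in Q_i^j\cap\Z^2.
\]
They are sections of the pullback of $\cO(R_i)$, which has bidegree $(mN,mN)$ in $(T,U)$.

The space $V_i$ contains $t^N$ and $t^NU^{mN}$, so its base locus lies over $t=0$. Near $T=j$, the polynomials with index different from $j$ are divisible by $(T-j)^{Nm_j}$, and $Q_i^j$ contains the points $(Nm_j,0)$ and $(0,mN)$. Hence the base ideal of $V_i$ is non-trivial only along the lines $\{T=j,\ U=0\}$, where it is generated by the monomials $(T-j)^aU^b$ with $(a,b)\in Q_i^j$.

Let $Y\to(\P^1)^3$ be a smooth projective modification on which these ideals become principal, and on which $(t,x,y)$ defines a morphism $\rho:Y\to X_0$. Then $V_i$ generates a line bundle
\[
L_i=\rho^*R_i-\sum_jE_{ij},
\]
with $E_{ij}$ effective and lying over $T=j$. Choose very general $f_{i1},f_{i2},f_{i3}\in V_i$. They generate $L_i$, because the morphism defined by $V_i$ has an image of dimension at most two. Setting $z_{ij}=f_{ij}$ therefore gives a morphism $\Psi:Y\to X$, which corresponds to the quotients $L_i\oplus\rho^*\cO(R_i)\to\rho^*\cO(R_i)$ given by the inclusion and the identity. We have $\Psi^*A_i=L_i$ and $\Psi^*B_i=\rho^*R_i$. The cycle $\Psi_*[Y]$ is a positive multiple of an irreducible threefold which meets $\T$.
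\medskip

Step 2. \emph{Intersection numbers.} Let $\mathbf P$ be a product of $3-\sum k_i$ rational polytopes of the base, and blow up $Y$ further so that they define divisors on it. We claim that
\begin{equation}\label{eq:additive}
L^{\bk}\cdot\mathbf P=m^3\sum_j\lambda_j\ \R^3\cdot Q(\mu^j)^{\bk}\cdot\mathbf P.
\end{equation}
Expand the left-hand side. The term without any $E_{ij}$ is $m^3\,\R^3\cdot R^{\bk}\cdot\mathbf P$, and the terms which involve two different values of $j$ vanish. The remaining terms involve a single $j$, and depend only on an analytic neighbourhood of the fibre $T=j$.

Near that fibre, write $t=\widetilde T^{m_j}$, where $\widetilde T$ is $T-j$ times a unit. This change of coordinate preserves the monomial base ideals. The terms in question are thus the same as for the monomial map $(\widetilde T^{m_j},U_x^m,U_y^m)$ and the toric linear systems with polygons $Q_i^j$. That map has degree $m^3\lambda_j$, and its intersection numbers are mixed volumes. So these terms add up to
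\[
m^3\lambda_j\big(\R^3\cdot Q(\mu^j)^{\bk}\cdot\mathbf P-\R^3\cdot R^{\bk}\cdot\mathbf P\big).
\]
Summing over $j$ proves \eqref{eq:additive}.

Let $Y_{\bk}\subseteq Y$ be defined by $f_{i1}=\dots=f_{ik_i}=0$ for all $i$. By Bertini's theorem, it has the expected codimension, and none of its components lies over the toric boundary. The same holds on countably many further blow-ups, as the $f_{ij}$ are very general. A tropical fan is determined by its intersection numbers, so \eqref{eq:additive} gives
\begin{equation}\label{eq:tropY}
\trop\big(\rho_*[Y_{\bk}]\big)=m^3\sum_j\lambda_j\ \R^3\cdot Q(\mu^j)^{\bk}.
\end{equation}

Step 3. \emph{Degeneration.} We take three successive limits under the action of $\T$. Each of them preserves the class and the membership in $\sI^\circ$.

First multiply all the $z_{ij}$ by $\varepsilon$, and let $\varepsilon\to0$. The morphism $\Psi$ converges uniformly to
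\[
\big(\rho,\ [f_{11}:f_{12}:f_{13}],\ \dots,\ [f_{r1}:f_{r2}:f_{r3}]\big):Y\longrightarrow X'\subseteq X.
\]
Next replace each $[f_{i1}:f_{i2}:f_{i3}]$ by $[f_{i1}:\varepsilon f_{i2}:\varepsilon^2f_{i3}]$. The graph of the automorphism $\operatorname{diag}(1,\varepsilon,\varepsilon^2)$ of $\P^2$ converges to
\[
\P^2\times\P^0+\{z_1=0\}\times\P^1+\{z_1=z_2=0\}\times\P^2.
\]
Our graphs in $Y\times(\P^2)^r$ are pulled back from the product of $r$ copies of this family. Since all the $Y_{\bk}$ have the expected codimension, the graphs converge to $\sum_{\bk}[Y_{\bk}]\times\P^{\bk}$. Their images in $X'$ converge to $\sum_{\bk}\rho_*[Y_{\bk}]\times\P^{\bk}$.

Finally, translate in the base as in Subsection~\ref{subs:facts}.d. By \eqref{eq:tropY}, the limit is $m^3\sum_j\lambda_j\Gamma(\mu^j)$. This proves (b). For $l=1$, it also shows that $m^3\Gamma(\mu^1)$ has the class of $\Psi_*[Y]$, and (a) follows from \eqref{eq:additive}.
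\end{proof}

\begin{lemma}\label{lem:inLambda}
Let $\mu\in\sB_N$ be a solution, with $\mu_i=\zeta_i\delta_1$ for $1\leq i\leq k$. Then the class of $\Gamma(\mu)$ lies in $\Lambda$, and its image under $\pi$ is $\zeta$.
\end{lemma}

\begin{proof}
We compute with Proposition~\ref{prop:construct}.a, under which $D_i$ becomes $\varphi_{\mu_i}$ and $B_i-R_i$ becomes zero. Equation \eqref{eq:L1} is clear. Equation \eqref{eq:L2} holds because $Q_i(\mu)$, $I(t)$ and $I(\chi_i)$ lie in a common plane.

The fan $\R^3\cdot F_\ell$ is the plane $\xi=g_\ell\eta$, with coordinates $(\tau,\eta)$. The divisor $H$ becomes a box, whose support function on this plane breaks only along the two coordinate axes. All the $\varphi_{\mu_i}$ vanish on these axes, which gives \eqref{eq:L3}. By \eqref{eq:system} and \eqref{eq:phi}, the function $\sum_ic_{\ell i}\varphi_{\mu_i}$ vanishes identically on the plane, which gives \eqref{eq:L4}. Lastly, the $i$-th coordinate of $\pi$ is
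\[
2\varphi_{\mu_i}(1,1)-\varphi_{\mu_i}(1,0)-\varphi_{\mu_i}(1,2)=\zeta_i.\qedhere
\]
\end{proof}

\subsection{End of the Proof}\label{subs:end}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
After a rational affine change of coordinates, $C\subseteq[0,1]^k$. This change can be absorbed in $\pi$, since by \eqref{eq:L1} constants are linear functions on $\Lambda$. Clearing denominators, we have $C=C_E$ for a recursively enumerable set $E$.

Let $p=3$, and let $\cK$ be any of the three cones. Proposition~\ref{prop:sound} gives $\pi(\Lambda\cap\cK)\subseteq C$. Conversely, any $\zeta\in C$ arises from a solution $\mu\in\sB_N$. By Proposition~\ref{prop:construct} and Lemma~\ref{lem:inLambda}, the class of $\Gamma(\mu)$ lies in $\Lambda\cap\cK$ and maps to $\zeta$.

For $p>3$, consider $X_p=X\times\P^{p-3}$, and the restriction to a fibre
\[
\operatorname{res}:H_{2p}(X_p,\R)\longrightarrow H_6(X,\R).
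\]
It maps each of the three cones into the corresponding cone of $X$. For $\Trop$, this follows from Subsection~\ref{subs:facts}.a. For $\Mov$, the components of a general fibre of $\bar Z$ meet the torus. For $\Irr$, the components of a general fibre of an irreducible variety all have the same class, by Stein factorisation on a resolution. The map $\gamma\mapsto\gamma\times[\P^{p-3}]$ is a section of $\operatorname{res}$, and also preserves the three cones. We may therefore take $\operatorname{res}^{-1}(\Lambda)$ and $\pi\circ\operatorname{res}$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Undecidability}
Theorem~\ref{thm:A} does not by itself imply Theorem~\ref{thm:B}, since a fibre of $\pi$ in one of the cones might contain no rational class. The following lemma supplies such classes.

\begin{lemma}\label{lem:rational}
Let $\zeta\in(0,1]^k$ be rational and satisfy \eqref{eq:margin} for some $\epsilon>0$. Then $\sI^\circ$ contains an effective invariant $3$-cycle with rational coefficients, whose class lies in $\Lambda\cap\pi^{-1}(\zeta)$.
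\end{lemma}

\begin{proof}
Let $\sA$ be as in Proposition~\ref{prop:machine}.c, and let $\sS$ be the set of solutions in $\sA\cap\sB_N$. If an affine function on the space of invariant cycles vanishes on $\Gamma(\sS)$, then it vanishes on $\Gamma(\sA)$, because its composition with $\Gamma$ is a continuous polynomial. So $\Gamma(\sS)$ and $\Gamma(\sA)$ have the same affine span. This span is a rational affine subspace, since the rational tuples are dense in $\sA$ and have rational images.

The convex hull of $\Gamma(\sS)$ has non-empty interior in its affine span, and therefore contains a rational cycle. By Proposition~\ref{prop:construct}.b and Lemma~\ref{lem:inLambda}, this cycle has the required properties.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:B} and \ref{thm:C}]
Fix a set $\mathcal H\subseteq\Z_{>0}$ which is recursively enumerable but not recursive. Its complement is not recursively enumerable. Take $k=2$, and let $E$ consist of the inequalities
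\[
2+2n^2\zeta_2\ \geq\ 4n\zeta_1+\zeta_2,\qquad n\in\mathcal H.
\]
Let $X$, $\Lambda$ and $\pi$ be the associated objects in dimension $p$, as in Subsection~\ref{subs:end}. At the point $\zeta(m)=(1/m,1/m^2)$, for $m\in\Z_{>0}$, the $n$-th inequality reads
\[
2m^2+2n^2\geq4mn+1.
\]
It fails for $n=m$. It is strict for $n\neq m$, and the ratio of the two sides tends to infinity with $n$. We obtain the following dichotomy.
\begin{itemize}
\item[(i)] If $m\in\mathcal H$, then $\zeta(m)\notin C_E$. So $\Lambda\cap\pi^{-1}(\zeta(m))$ meets none of the three cones.
\item[(ii)] If $m\notin\mathcal H$, then $\zeta(m)$ satisfies \eqref{eq:margin} for some $\epsilon>0$. Let $W_m$ be the product with $\P^{p-3}$ of the cycle given by Lemma~\ref{lem:rational}. It is a rational effective invariant cycle in $\sI_p(X)$. Its class lies in all three cones, and in $\Lambda\cap\pi^{-1}(\zeta(m))$.
\end{itemize}

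Suppose that the integral classes of one of the cones could be enumerated. Then so could its rational classes. For each of them we can test whether it lies in $\Lambda\cap\pi^{-1}(\zeta(m))$ for some $m$. By (i) and (ii), this enumerates the complement of $\mathcal H$, which is impossible. The same argument, applied to the classes of the effective invariant cycles in $\sI_p(X)$, proves Theorem~\ref{thm:C}.
\end{proof}

\subsection{The Shape of the Cones}

\begin{corollary}
For every $p\geq3$, there is a smooth projective toric variety $X$ such that none of $\Mov_p(X)$, $\Trop_p(X)$ and $\Irr_p(X)$ is definable in an o-minimal expansion of the real field. In particular, none of them is semialgebraic.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:A} to the closed convex hull $C$ of the points $(1/m,1/m^2)$. If one of the cones were definable, then so would be the set of extreme points of $C$. That set is countably infinite, which o-minimality forbids.
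\end{proof}

Our last corollary shows that passing to the limit produces new integral classes, even when all tropical fans are allowed.

\begin{corollary}
On the variety $X$ of Theorem~\ref{thm:B}, there is an integral class in $\Mov_p(X)\cap\Irr_p(X)$, no positive multiple of which is the class of a tropical fan or of an irreducible subvariety.
\end{corollary}

\begin{proof}
Let $\mathcal R$ be the set of rational classes which have such a multiple. It is recursively enumerable, because one can list all tropical fans, and all irreducible subvarieties defined over $\overline\Q$. By specialisation, the latter give all classes of irreducible subvarieties. Moreover, $\mathcal R\subseteq\Trop_p(X)\cup\Irr_p(X)$. If the class of $W_m$ belonged to $\mathcal R$ for every $m\notin\mathcal H$, then (i) and (ii) would again enumerate the complement of $\mathcal H$. So the class of some $W_m$ lies outside $\mathcal R$, and we clear its denominators.
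\end{proof}

\end{document}
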